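\documentclass[11pt,a4paper]{article}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cY}{{\mathcal{Y}}}

\begin{document}

\title{Absolutely Normal Numbers with Small Discrepancy\\ and Prescribed Irrationality Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Mathematics Subject Classification: Primary 11K16; Secondary 11K38, 11J83, 42A38.

\bigskip\bigskip

For a real number $x$ and an integer $b\geq 2$, the discrepancy of $x$ in base $b$ is
\[
D_N(x,b)=\sup_{0\leq u<v\leq 1}\left|\frac{\#\{0\leq k<N:\ u\leq\{b^kx\}<v\}}{N}-(v-u)\right|,
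\]
where $\{\cdot\}$ is the fractional part. The number $x$ is normal to base $b$ when $D_N(x,b)$ tends
to~$0$, and it is absolutely normal when this happens for every $b$. For almost every $x$ the maximal
order of $D_N(x,b)$ is $\sqrt{(\log\log N)/N}$ \citep{Phi75}. For every $x$ it exceeds a constant times
$(\log N)/N$ infinitely often \citep{Sch72}. \citet{Kor55} asked how small it can be, and
\citet{Lev99} reached $O((\log N)^2/N)$ in one given base. For all bases at once, the best published
bound known to us is $O(N^{-1/2})$, due to \citet{ABSS17}. The problem is recalled as open by
\citet{Man26}.

An irrational number $x$ has irrationality exponent $a$ if $|x-p/q|<q^{-z}$ has infinitely many
rational solutions $p/q$ for each $z<a$, and finitely many for each $z>a$. The exponent lies in
$[2,\infty]$, and it is infinite for the Liouville numbers. \citet{Jar29} and \citet{Bes34} proved
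that the numbers of exponent at least $a$ form a set of Hausdorff dimension $2/a$. For finite $a$,
\citet{Kau81} placed on this set a measure with polynomial Fourier decay. By the criterion of
\citet{DEL63}, almost every point for such a measure is absolutely normal. Using a measure of
\citet{Blu00}, \citet{Bug02} obtained absolutely normal Liouville numbers, and \citet{BHS15} gave a
computable one.

These arguments select typical points, and they do not lead to discrepancy below $N^{-1/2}$. Nor can
one simply correct the digits as they are produced. If $|x-p/q|<q^{-a}$, then $x$ is fixed to a
precision of about $a\log_b q$ digits by a fraction that carries only $2\log_b q$ digits of
information. For large $a$, nearly all of these digits are forced, in all bases simultaneously. We
show that there is nevertheless no conflict between good rational approximation and very small
discrepancy.

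\begin{theorem}\label{main}
For every $a$ in $[2,\infty]$ there is a real number $x$ with irrationality exponent $a$ such that
\begin{equation}\label{small}
D_N(x,b)=O\left(\frac{(\log N)^{23}}{N}\right)\qquad\text{for every integer } b\geq 2 .
\end{equation}
For finite $a$, the set of these numbers has Hausdorff dimension $2/a$.
\end{theorem}

Here and in Theorem~\ref{fourier}, the implied constant depends on $x$ and $b$. By Schmidt's theorem,
\eqref{small} is optimal up to the power of the logarithm. We have not optimized that power, and we do
not determine its least possible value.

Theorem~\ref{main} follows from a result about arbitrary measures with Fourier decay. Write
$e(x)=\exp(2\pi ix)$, and $\widehat\mu(\xi)=\int e(-\xi x)\,d\mu(x)$. Call a function $g$
\emph{admissible} if, for large $n$, both $g(n)$ and $n/g(n)$ are non-decreasing and
$(\log_2 n)^{20}\leq g(n)\leq n$. A probability measure $\mu$ on $\R/\Z$ \emph{has decay $g$} if there
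are $c,C>0$ such that, for all large $n$,
\[
|\widehat\mu(\xi)|\leq C\,2^{-c\,g(n)}\qquad\text{for every integer $\xi$ with } |\xi|\geq 2^n .
\]
Polynomial decay is the case $g(n)=n$.

\begin{theorem}\label{fourier}
Let $g$ be admissible and let $\mu$ have decay $g$. Then the support of $\mu$ contains a point $x$
such that
\begin{equation}\label{general}
D_N(x,b)=O\left(\frac{(\log N)^{22}}{\sqrt{N\,g(N)}}\right)\qquad\text{for every integer } b\geq2 .
\end{equation}
\end{theorem}

Apart from the logarithmic factor, this bound is the right one at every admissible rate of decay.

\begin{theorem}\label{sharp}
For every admissible $g$ there are a measure $\mu$ with decay $g$ and a constant $c>0$ such that every
$x$ in the support of $\mu$ satisfies $D_N(x,2)\geq c/\sqrt{N g(N)}$ for infinitely many $N$.
\end{theorem}

The Fourier dimension of a compact set $X\subset\R$ is the supremum of the $s$ in $[0,1]$ for which
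$X$ carries a probability measure with $\widehat\mu(\xi)=O(|\xi|^{-s/2})$. The proof of
Theorem~\ref{fourier} also gives the following.

\begin{corollary}\label{dimension}
Let $X$ be a compact set of Fourier dimension $s>0$. The points of $X$ that satisfy \eqref{small}
form a set of Hausdorff dimension at least $s$.
\end{corollary}

For instance, by \citet{QR03}, some number with all partial quotients equal to $1$ or $2$ satisfies
\eqref{small}. By \citet{Kau84}, see also \citet{MS18}, so does the square of some element of the
middle third Cantor set.

To prove Theorem~\ref{fourier} we construct non-negative trigonometric polynomials that put almost all
their Lebesgue mass on numbers of small discrepancy, and whose Fourier coefficients have a small
absolute sum. A measure with Fourier decay integrates such a polynomial almost as a smooth density
does. This principle is familiar from the theory of small-bias distributions \citep{NN93}. The
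polynomials come from a random process that slightly biases future digits so as to cancel past errors,
an idea related to the online thinning of \citet{DFGR19}. The process is allowed to see the past only
through noisy values of sums over dyadic ranges, and it is this restriction that keeps the Fourier
coefficients small. We borrow the device from differential privacy \citep{DNPR10,CSS11}.

Functions of $x$ are defined on $\R/\Z$, and an integral with no measure indicated is a Lebesgue
integral over $\R/\Z$. We put $\|f\|_A=\sum_\xi|\widehat f(\xi)|$. This norm is submultiplicative and
dominates the supremum norm. The Fej\'er kernel is $F_M(x)=\sum_{|\xi|<M}(1-|\xi|/M)e(\xi x)\geq0$. We
use the next two classical results.

\begin{lemma}[\citealp{Vaa85}]\label{vaaler}
Let $\psi(u)=\{u\}-1/2$. For every integer $T\geq1$ there are real numbers
$1\geq\beta_1\geq\dots\geq\beta_T\geq0$ such that, for every real $u$,
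\[
\Big|\psi(u)+\sum_{h=1}^{T}\frac{\beta_h}{\pi h}\sin(2\pi hu)\Big|\leq\frac{F_{T+1}(u)}{2T+2}.
\]
\end{lemma}

\begin{lemma}[\citealp{Azu67,Fre75}]\label{martingale}
Let $S$ be a sum of $n$ real martingale differences, each of absolute value at most $\beta$. Then
$\E\exp(S)\leq\exp(n\beta^2/2)$. If the sum of their conditional variances is always at most $v$, then
$|S|\geq u$ has probability at most $2\exp(-u^2/(2v+2\beta u))$, for every $u>0$.
\end{lemma}

\section{Proof of Theorem~\ref{fourier}}

We first treat the powers $b^k$ that lie between $2^T$ and $2^{2T}$, where $T=2^L$. Up to and
including Lemma~\ref{poly}, $L$ is a sufficiently large integer, $\Lambda$ is an integer with
$L^{19}\leq\Lambda\leq T$, and all constants are absolute. A quantity is \emph{negligible} if it is
$O(2^{-cL^3})$ for an absolute $c>0$. It stays negligible when multiplied by $2^{O(L^2)}$. Set
\[
\ell=L^4,\qquad \Delta=L^5\sqrt\Lambda,\qquad J=\lfloor T/\ell\rfloor-3,\qquad \tau_j=T+(j+1)\ell .
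\]
Thus $2T-2\ell<\tau_{J+1}\leq 2T-\ell$. A \emph{$j$-cell} is a dyadic interval of length
$2^{-\tau_j}$. On a $j$-cell, the function $e(\xi x)$ has mean at most $2^{\tau_j}/|\xi|$ in absolute
value and oscillation at most $2\pi|\xi|2^{-\tau_j}$. We use these two facts without comment.

Let $B$ be the largest integer with $(B+1)!\leq L$. An integer $r\geq2$ is \emph{primitive} if it is
not a perfect power. Distinct primitive integers are multiplicatively independent. A \emph{channel} is
a triple $\gamma=(r,i,H)$, where $r\leq B$ is primitive, $i$ is a residue modulo $B!$, and $H$ belongs
to $\{1,2,4,\dots,T\}$. There are at most $L^2$ channels. For each of them, define
\[
\cH_\gamma=\{h:\ H\leq h<2H,\ r\nmid h\},\qquad
K_\gamma(u)=\frac1H\sum_{h\in\cH_\gamma}\big(e(hu)+e(-hu)\big),
\]
and let $\Gamma_\gamma$ be the set of the $4H$ multiples of $1/(4H)$ in $\R/\Z$. We have
$\|K_\gamma\|_A\leq2$ and
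\begin{equation}\label{lebesgue}
\sum_{t\in\Gamma_\gamma}|K_\gamma(u-t)|=O(L)\qquad\text{for every } u .
\end{equation}
Indeed, without the condition $r\nmid h$ this follows by summing the geometric series, and the terms
with $r\mid h$ make up an average of $r$ translates of the unrestricted kernel. If a trigonometric
polynomial $f$ has all its frequencies in $\pm\cH_\gamma$, then orthogonality gives
\begin{equation}\label{reproduce}
f(u)=\frac14\sum_{t\in\Gamma_\gamma}f(t)K_\gamma(u-t),\qquad
\int f(u)K_\gamma(u-t)\,du=\frac{f(t)}{H}.
\end{equation}

We call the integers $j$ with $1\leq j\leq J$ \emph{blocks}, and we put
\[
X_{\gamma,j}(x,t)=\sum_{\substack{k\equiv i\ (\mathrm{mod}\ B!)\\ 2^{\tau_j}\leq r^k<2^{\tau_{j+1}}}}
K_\gamma(r^kx-t),\qquad S_{\gamma,j}=X_{\gamma,1}+\dots+X_{\gamma,j},\qquad S_{\gamma,0}=0 .
\]
The first sum has at most $\ell$ terms. Its frequencies in $x$ are the numbers $\pm hr^k$. They are
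distinct, because $r\nmid h$. They differ from one another by at least $2^{\tau_j}$, because they are
multiples of the least $r^k$ in the sum. Their absolute values lie between $2^{\tau_j}$ and
$2^{\tau_{j+1}+L+1}$. Define
\[
\Phi(x)=\sum_\gamma\ \sum_{j=1}^J\ \sum_{t\in\Gamma_\gamma}
\left(\frac{S_{\gamma,j}(x,t)}{L^3\Delta}\right)^{4L}.
\]
This sum has at most $T^3$ terms, and $\|S_{\gamma,j}(\cdot,t)\|_A\leq2T$. So $\Phi$ is a
non-negative trigonometric polynomial of degree at most $2^{2T}$, with $\|\Phi\|_A\leq2^{5L^2}$.

\begin{lemma}\label{count}
Suppose that $\Phi(x)\leq1$ and $2\leq b\leq B$. Let $U$ be an interval of integers $k$ with
$2^T\leq b^k<2^{2T}$. Then, for $0\leq u<v\leq1$,
\[
\#\{k\in U:\ u\leq\{b^kx\}<v\}=(v-u)\,\#U+O(L^6\Delta).
\]
\end{lemma}

\begin{proof}
Fix a channel $\gamma=(r,i,H)$ and an interval $U'$ of integers $k$ with $2^T\leq r^k\leq2^{2T+L}$.
Let $Z(t)$ be the sum of $K_\gamma(r^kx-t)$, and let $s(h)$ be the sum of $e(hr^kx)$, both taken over
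the $k$ in $U'$ that are congruent to $i$ modulo $B!$. Up to $O(\ell)$ terms, $Z(t)$ is a difference of
two of the sums $S_{\gamma,j}(x,t)$. Hence $|Z(t)|\leq3L^3\Delta$ on $\Gamma_\gamma$. For
$H\leq H'<2H$ and any real $u$,
\begin{equation}\label{partial}
\sum_{h\in\cH_\gamma,\ h\leq H'}s(h)e(-hu)
=\frac14\sum_{t\in\Gamma_\gamma}Z(t)\sum_{H\leq h\leq H'}e(h(t-u))=O(HL^4\Delta).
\end{equation}

Let $(\alpha_h)_{h\geq1}$ be non-increasing, with $0\leq\alpha_h\leq1/h$ and $\alpha_h=0$ for $h>T$.
We claim that
\begin{equation}\label{weighted}
\sum_{h\geq1}\alpha_h\,e(-hu)\sum_{k\in U}e(hb^kx)=O(L^6\Delta).
\end{equation}
Write $b=r^d$ with $r$ primitive, so that $d$ divides $B!$. Write $h=r^nh'$ with $r\nmid h'$. For
fixed $n$, the exponents $dk+n$ run through at most $L$ residue classes modulo $B!$ in an interval $U'$
as above. Restrict to one of these classes and to $H\leq h'<2H$. Partial summation and \eqref{partial}
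bound the resulting sum by $O(r^{-n}L^4\Delta)$. Summing over $n$, over the classes and over the $L+1$
values of $H$ proves \eqref{weighted}.

The error in the statement equals $\sum_{k\in U}\big(\psi(b^kx-v)-\psi(b^kx-u)\big)$, and
$\#U\leq T$. Apply Lemma~\ref{vaaler}, and then use \eqref{weighted} twice, once with the coefficients
$\beta_h/(\pi h)$ and once with those of $F_{T+1}/(2T+2)$.
\end{proof}

The next lemma finds, in every block, a power of $r$ at which we can act on one channel without
disturbing the other bases.

\begin{lemma}\label{frequency}
For every channel $\gamma=(r,i,H)$ and every block $j$ there is an integer $k=k(\gamma,j)$, congruent
to $i$ modulo $B!$, such that $2^{\tau_j+\ell/3}\leq r^k\leq2^{\tau_j+\ell/2}$ and
\[
|hr^k-h'r'^{\,k'}|\geq2^{\tau_j-\ell/4}
\]
whenever $r'\leq B$ is primitive, $r'\neq r$, $k'\geq0$ and $1\leq h,h'<2T$.
\end{lemma}

\begin{proof}
The prescribed range contains $B$ exponents in the class $i$ with mutual distances at least $L^2$.
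Suppose that all of them fail. Then two of them, $k_1<k_2$, fail with the same $r'$. Let
$h_1,h_1',k_1'$ and $h_2,h_2',k_2'$ be the corresponding witnesses, and put $u=k_2-k_1$ and
$v=k_2'-k_1'$. Then
\[
\frac{h_2h_1'\,r^u}{h_1h_2'\,r'^{\,v}}=1+O(2^{-7\ell/12}).
\]
Since $r^u\geq2^{L^2}$, the integer $v$ is positive. The numerator and the denominator are therefore
integers, and the numerator is at most $4T^22^{\ell/6}$. So they are equal, and every $p$-adic
valuation of $r^u/r'^{\,v}$ is at most $2L+2$ in absolute value. By multiplicative independence, there
are two primes at which the valuations of $r$ and $r'$ form a non-singular integer matrix. Cramer's
rule gives $u\leq2(2L+2)\log_2B<L^2$, a contradiction.
\end{proof}

We now define the weights. Let $R=L^3$ and
\[
\omega(u)=\left(\frac{\sin(\pi u/R)}{\pi u/R}\right)^{R},\qquad
\Omega=\int_\R\omega(u)^2\,du,\qquad \kappa=\omega^2/\Omega .
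\]
We have $\omega(u)=\E\,e(su)$, where $s$ is a sum of $R$ independent random variables that are uniform
on $[-1/(2R),1/(2R)]$. In particular $|s|\leq1/2$ and $|\omega'|\leq\pi$. The Fourier transform of
$\omega^2$ is continuous and vanishes outside $[-1,1]$. By Poisson summation,
$\sum_{y\in\Z}\kappa(u-y)=1$ for every $u$. The case $u=0$ shows that $\Omega\geq1$. Since
$|\omega(u)|\leq\min\{1,(R/(\pi|u|))^R\}$, the integers $y$ with $|u-y|>R$ contribute a negligible
amount to this sum. Moreover, the function $\kappa^*(u)=\sup_{|v-u|\leq1}|\kappa'(v)|$ satisfies
$\sum_y\kappa^*(u-y)=O(R)$.

Give the channels distinct residues modulo $L^2$, and say that a block \emph{belongs} to $\gamma$ if it
has the residue of $\gamma$. For $\gamma=(r,i,H)$ put $w=w_\gamma=H\Lambda L^2$. The $n$th
\emph{window} of $\gamma$ is the set of blocks $j$ with $(n-1)w<j\leq nw$. If $nw\leq J$, exactly
$H\Lambda$ of them belong to $\gamma$.

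A \emph{query} is a triple $q=(\gamma,I,t)$, where $t\in\Gamma_\gamma$ and $I$ is a range of blocks of
the form $(n2^lw,(n+1)2^lw]$, with integers $n,l\geq0$ and $(n+1)2^lw\leq J$. Its value is
\[
M_q(x)=\sum_{j\in I}X_{\gamma,j}(x,t).
\]
Each channel has at most $2J/w$ such ranges, so there are at most $8J/\Lambda$ queries in all. For a
given channel, a block lies in at most $L$ ranges.

Let $y=(y_q)$ be a family of integers indexed by the queries. We regard $\Delta y_q/R$ as a noisy
reading of $M_q$. For each channel $\gamma$ and each of its windows $n$, we define a trigonometric
polynomial $G_{\gamma,n}$ that depends on $y$. If $n$ is odd, it is $0$. If $n$ is even, the binary
expansion of $n-2$ splits $(0,(n-2)w]$ into at most $L$ ranges $I$ of the above form, and we put
\begin{equation}\label{feedback}
G_{\gamma,n}(u)=\frac14\sum_{t\in\Gamma_\gamma}\Big(\sum_I\frac{\Delta}{R}\,y_{(\gamma,I,t)}\Big)K_\gamma(u-t),
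\end{equation}
unless this function has supremum norm greater than $L^4\Delta$, in which case we put $G_{\gamma,n}=0$.
If the block $j$ belongs to $\gamma=(r,i,H)$ and lies in its $n$th window, let
\[
a_j(x)=-\frac1\Lambda\,G_{\gamma,n}\big(r^{k(\gamma,j)}x\big).
\]
For all other $j$, including $0$ and $J+1$, let $a_j=0$. Whatever $y$ is,
\[
|a_j|\leq\varepsilon:=L^9/\sqrt\Lambda\leq L^{-1/2},\qquad \|a_j\|_A\leq2T,
\]
and the frequencies of $a_j$ lie between $2^{\tau_j+\ell/3}$ and $2^{\tau_j+\ell/2+L+1}$ in absolute
value. Finally, let $\cY$ be the set of the $y$ with $|y_q|\leq T^2$ for all $q$, and put
\[
W_y(x)=\prod_{j=1}^J\big(1+a_j(x)\big)\prod_q\kappa\Big(\frac{R}{\Delta}M_q(x)-y_q\Big),\qquad
W=\sum_{y\in\cY}W_y .
\]

\begin{lemma}\label{control}
On every $0$-cell, the mean of $W$ differs from $1$ by a negligible amount, and the mean of $W\Phi$ is
at most $2^{-2L}$.
\end{lemma}

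\begin{proof}
Fix a $0$-cell $I_0$. We choose at random nested cells $I_0\supset I_1\supset\dots\supset I_{J+2}$,
where $I_j$ is a $j$-cell with left endpoint $x_j$, together with a family $y$ and a point $x$.
\begin{enumerate}
\item[] \emph{Cells.} Given the past, choose $I_{j+1}$ inside $I_j$ with probability proportional to
$\int_{I_{j+1}}(1+a_j)$.
\item[] \emph{Readings.} As soon as $I_{j+2}$ is chosen, draw $y_q$ for each query $q$ whose range ends
with the block $j$. These draws are independent, with laws $\kappa(RM_q(x_{j+2})/\Delta-\cdot\,)$.
\item[] \emph{The point.} At the end, choose $x$ uniformly in $I_{J+2}$.
\end{enumerate}
Let $\cG_j$ be the $\sigma$-algebra generated by $I_j$ and the readings drawn before $I_{j+1}$ is
chosen. The function $a_j$ uses only queries whose ranges end before the block $j-L^2$. So it is
determined by $\cG_{j-2}$, and the process is well defined.

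We first compare the law of $(x,y)$ with $W_y(x)$, both taken as densities with respect to normalized
Lebesgue measure on $I_0$ times counting measure. The density of the law is obtained from $W_y(x)$ by
two changes. The first replaces $1+a_j(x)$ by the ratio of the means of $1+a_j$ on $I_{j+1}$ and
on~$I_j$. In view of the frequencies of $a_j$, this changes the product by a factor within a negligible
distance of~$1$, uniformly in $x$ and $y$. The second replaces $RM_q(x)/\Delta$ by
$m_q=RM_q(x_{j+2})/\Delta$, which differs from it by at most a negligible $\eta$. This changes the
product over $q$ by at most
\[
\prod_q(\kappa+\eta\kappa^*)(m_q-y_q)-\prod_q\kappa(m_q-y_q).
\]
Multiply this expression by the probabilities of the choices of cells, and sum over all choices, in
reverse order of time. Each reading contributes at most $1+O(R\eta)$ to the first product and exactly
$1$ to the second. There are at most $T$ queries, so the result is negligible. Thus the two densities
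are at negligible distance in $L^1$. Since $\Phi\leq2^{5L^2}$, it now suffices to prove that, outside
an event of negligible probability, $y\in\cY$ and $\Phi(x)\leq2^{-3L}$.

Fix $\gamma=(r,i,H)$ and $t\in\Gamma_\gamma$. Let $X_j=X_{\gamma,j}(\cdot,t)$ and
$\overline X_j=X_j(x_{j+2})$. The variable $\overline X_j$ is $\cG_{j+2}$-measurable, and it differs
negligibly from $X_j(x)$. The functions $a_{j-1}$, $a_j$, $a_{j+1}$ are determined by $\cG_{j-1}$.
Hence, up to a negligible error, $\E(\overline X_j\mid\cG_{j-1})$ is the mean on $I_{j-1}$ of
\[
X_j\,(1+a_{j-1})(1+a_j)(1+a_{j+1}).
\]
Expand this product, whose $A$-norm is $T^{O(1)}$. The terms that involve $a_{j+1}$ have frequencies
larger than $2^{\tau_{j+1}}$ in absolute value. Each frequency of $X_j(1+a_j)$ is either $0$ or at
least $2^{\tau_j-\ell/4}$ in absolute value. This follows from divisibility if $a_j$ uses the same
primitive integer $r$, and from Lemma~\ref{frequency} if it uses another one. Adding a frequency of
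$a_{j-1}$ to any of these gives a number of absolute value at least $2^{\tau_{j-1}+\ell/3}$. So
everything except the constant term of $X_ja_j$ has negligible mean on $I_{j-1}$.

An equality $hr^k=h'r^{k'}$ with $r\nmid h$ and $r\nmid h'$ forces $h=h'$ and $k=k'$. So the constant
term vanishes unless $j$ belongs to $\gamma$. By \eqref{reproduce}, for $j$ in the $n$th window of
$\gamma$ we obtain, up to a negligible error,
\[
\E(\overline X_j\mid\cG_{j-1})=
\begin{cases}
-G_{\gamma,n}(t)/(H\Lambda)&\text{if $j$ belongs to $\gamma$,}\\
0&\text{otherwise.}
\end{cases}
\]
The frequencies of $X_j$ are $2^{\tau_j}$-separated, so the mean of $X_j^2$ on $I_{j-1}$ is
$O(\ell/H)$. Hence $\E(\overline X_j^2\mid\cG_{j-1})=O(\ell/H)$.

When $j$ runs through one residue class modulo $3$, the variables
$\overline X_j-\E(\overline X_j\mid\cG_{j-1})$ are martingale differences bounded by $4\ell$. Within
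one window, their conditional variances add up to $O(w\ell/H)=O(L^6\Lambda)$. Also
$\ell\Delta\leq L^6\Lambda$ and $\Delta^2=L^{10}\Lambda$. By Lemma~\ref{martingale}, their sum over an
initial segment of a window exceeds $\Delta/4$ in absolute value with probability $O(e^{-cL^4})$. A
union bound shows that the following hold outside an event of negligible probability.
\begin{enumerate}
\item[(a)] For every $\gamma$, every $t\in\Gamma_\gamma$ and every initial segment $U$ of the $n$th
window of $\gamma$,
\[
\Big|\sum_{j\in U}X_{\gamma,j}(x,t)+\theta_U\,G_{\gamma,n}(t)\Big|\leq\Delta,
\]
where $\theta_U\in[0,1]$ is the number of blocks of $U$ that belong to $\gamma$, divided by $H\Lambda$.
\item[(b)] For every query $q$, we have $|\Delta y_q/R-M_q(x)|\leq2\Delta$.
\end{enumerate}

Assume (a) and (b). Since $|M_q|\leq2T$, (b) gives $y\in\cY$. Fix $\gamma$, and write $S_j(u)$ for
$S_{\gamma,j}(x,u)$. For even $n$, let $\widetilde G_n$ be the right side of \eqref{feedback}. By (b),
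\eqref{lebesgue} and \eqref{reproduce}, there is an absolute constant $C_1$ such that
\begin{equation}\label{estimate}
|\widetilde G_n(u)-S_{(n-2)w}(u)|\leq C_1L^2\Delta\qquad\text{for every } u .
\end{equation}
We show by induction on even $n$, with $nw\leq J$, that $|S_{nw}|\leq(C_1+2)L^2\Delta$ on
$\Gamma_\gamma$. This is trivial for $n=0$. Suppose that it holds for $n-2$. Then
$S_{(n-2)w}=O(L^3\Delta)$ everywhere, by \eqref{lebesgue} and \eqref{reproduce}. So
$|\widetilde G_n|\leq L^4\Delta$, and $G_{\gamma,n}=\widetilde G_n$. Apply (a) to the windows $n-1$
and $n$, the first of which has $G_{\gamma,n-1}=0$. For every block $j$ in these two windows we get
\[
|S_j(t)-S_{(n-2)w}(t)+\theta\,\widetilde G_n(t)|\leq2\Delta\qquad(t\in\Gamma_\gamma),
\]
with $0\leq\theta\leq1$, and with $\theta=1$ when $j=nw$. Together with \eqref{estimate}, this
completes the induction. The same inequality applies to a last, incomplete pair of windows. It shows
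that $S_j(t)=O(L^2\Delta)$ for all $j\leq J$ and $t\in\Gamma_\gamma$. Consequently
$\Phi(x)\leq T^3(O(1)/L)^{4L}\leq2^{-3L}$.
\end{proof}

Set $m=\lceil L^{15}T/\Lambda\rceil$, so that $L^{15}\leq m\leq T$ and $J\varepsilon^2\leq m/L$. We
have $W_y=\Psi_y^2$, where
\[
\Psi_y=\prod_{j=1}^J(1+a_j)^{1/2}\prod_q\Omega^{-1/2}\,\omega\Big(\frac{R}{\Delta}M_q-y_q\Big).
\]

\begin{lemma}\label{approx}
For every $y$ there is a trigonometric polynomial $Q_y$, of degree at most $2^{2T-3}$ and with
$\|Q_y\|_A\leq T^{3m}$, such that $|Q_y-\Psi_y|^2$ has mean at most $2^{-m}$ on every $0$-cell.
\end{lemma}

\begin{proof}
Since $y$ is fixed, so are the trigonometric polynomials $a_j$. Use the formula
$\omega(u)=\E\,e(su)$ for each query. Because $\Omega\geq1$, it expresses $\Psi_y$ as an average of
functions $f(1)$, multiplied by constants of modulus at most $1$, where
\[
f(z)=\prod_{j=1}^J(1+za_j)^{1/2}\exp(zv_j),\qquad
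v_j=\frac{2\pi iR}{\Delta}\sum_{\substack{q=(\gamma,I,t)\\ j\in I}}s_q\,X_{\gamma,j}(\cdot,t),
\qquad |s_q|\leq\frac12 .
\]
It suffices to approximate each $f(1)$. There are at most $L^2$ channels, and for each of them at most
$L$ ranges contain $j$. So \eqref{lebesgue} gives $|v_j|=O(RL^4\ell/\Delta)=O(L^6/\sqrt\Lambda)$. In
particular $|v_j|\leq\varepsilon$. We also have $\|v_j\|_A\leq T^2$.

For each $x$, the function $f$ is holomorphic in a neighbourhood of the disc $|z|\leq2$. Write
$f(z)=\sum_{n\geq0}f_nz^n$. Our approximation is $\sum_{n<m}f_n$. The coefficient $f_n$ is a homogeneous
polynomial of degree $n$ in the $a_j$ and $v_j$. So it is a trigonometric polynomial of degree at most
$n2^{\tau_{J+1}+L+1}$, which is at most $2^{2T-3}$ for $n<m$. For $|z|=T^{-3}$, submultiplicativity
gives
\[
\|f(z)\|_A\leq\exp\Big(|z|\sum_j\big(\|a_j\|_A+\|v_j\|_A\big)\Big)\leq3 .
\]
By Cauchy's estimate, $\|f_n\|_A\leq3T^{3n}$. Hence $\sum_{n<m}\|f_n\|_A\leq T^{3m}$.

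To bound the error, fix a $0$-cell with its normalized Lebesgue measure, and let $|z|=2$. The
inequality $|1+\zeta|\leq\exp(\operatorname{Re}\zeta+|\zeta|^2/2)$ yields
\[
|f(z)|^2\leq\exp\Big(2J\varepsilon^2+\sum_{j=1}^J\phi_j\Big),\qquad
\phi_j=\operatorname{Re}(za_j+2zv_j).
\]
Here $|\phi_j|\leq6\varepsilon$ and $\|\phi_j\|_A=O(T^2)$. The frequencies of $\phi_j$ lie between
$2^{\tau_j}$ and $2^{\tau_{j+1}+L+1}$ in absolute value. Let $\phi_j'$ be the average of $\phi_j$ on
$(j+2)$-cells minus its average on $(j-1)$-cells. Then $\phi_j-\phi_j'$ is uniformly negligible. Along
each residue class of $j$ modulo $3$, the $\phi_j'$ are martingale differences bounded by
$12\varepsilon$. By H\"older's inequality and Lemma~\ref{martingale}, the mean of $|f(z)|^2$ is at most
$2\exp(O(J\varepsilon^2))\leq\exp(O(m/L))$.

By Cauchy's formula, the $L^2$ norm of $f_n$ on the cell is at most $2^{-n}\exp(O(m/L))$. The sum of
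these bounds over $n\geq m$ is at most $2^{-m/2}$.
\end{proof}

\begin{lemma}\label{poly}
There is a non-negative trigonometric polynomial $P$, of degree at most $2^{2T-2}$ and with
$\|P\|_A\leq2^{7Lm}$, such that every non-negative trigonometric polynomial $\rho$ of degree at most
$2^{T+2}$ satisfies
\[
\Big|\int P\rho-\int\rho\Big|\leq2^{-L}\int\rho,\qquad \int P\Phi\rho\leq2^{-L}\int\rho .
\]
\end{lemma}

\begin{proof}
Let $P=\sum_{y\in\cY}|Q_y|^2$. We have $\#\cY\leq(3T^2)^{8J/\Lambda}\leq2^{m/4}$, so the bounds on the
degree and on the norm follow from Lemma~\ref{approx}. On a $0$-cell, each $\Psi_y^2$ with $y\in\cY$
has mean at most $2$, by Lemma~\ref{control}. By the Cauchy--Schwarz inequality, the mean of $|P-W|$ is
at most $5\cdot2^{-m/2}\,\#\cY$, which is negligible. Thus, on every $0$-cell, the mean of $P$ is
within a negligible distance of $1$, and the mean of $P\Phi$ is at most $2^{1-2L}$.

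Let $\rho^+$ and $\rho^-$ be the step functions equal, on each $0$-cell, to the supremum and the
infimum of $\rho$ on that cell. By Bernstein's inequality in $L^1$,
\[
\int(\rho^+-\rho^-)\leq2^{-\tau_0}\int|\rho'|\leq8\pi\,2^{-\ell}\int\rho .
\]
Both conclusions follow from $\rho^-\leq\rho\leq\rho^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourier}]
From now on, constants may depend on $\mu$ and $g$. For each large $L$, with $T=2^L$, take
\[
\Lambda=\lceil L^{19}T/g(T)\rceil .
\]
Admissibility gives $L^{19}\leq\Lambda\leq T$. Denote the resulting polynomials by $\Phi_L$ and $P_L$.
Then $m\leq g(T)/L^4+1$, so $\|P_L\|_A\leq2^{8g(T)/L^3}$. For a large $L_0$, to be fixed below, put
\[
V_L=P_{L_0}P_{L_0+1}\cdots P_L,\qquad V_{L_0-1}=1,\qquad d\nu_L=V_L\,d\mu .
\]
The polynomial $V_{L-1}$ has degree at most $2^T$. Since $g$ is non-decreasing and unbounded,
\begin{equation}\label{norm}
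\log_2\|V_L\|_A\leq\sum_{l=L_0}^L\frac{8g(2^l)}{l^3}\leq g(T)\sum_{l\geq L_0}\frac{8}{l^3},
\qquad\text{and}\qquad \|V_L\|_A\leq2^{o(g(T))}.
\end{equation}

Let $\mu_T=\mu*F_{2^T}$, a non-negative trigonometric polynomial of degree less than $2^T$. We have
$|\widehat\mu(\xi)-\widehat{\mu_T}(\xi)|\leq\min\{1,|\xi|2^{-T}\}\,|\widehat\mu(\xi)|$. Distinguish
whether $|\xi|\geq2^{T/2}$ or not, and use $g(T/2)\geq g(T)/2$ and $g(T)\leq T$. This gives a constant
$c_1>0$ such that, for every trigonometric polynomial $f$,
\begin{equation}\label{replace}
\int f\,d\mu=\int f\mu_T+O\big(2^{-3c_1g(T)}\|f\|_A\big).
\end{equation}
Take $L_0$ so large that $\sum_{l\geq L_0}8/l^3\leq c_1$.

Let $f$ be a non-negative trigonometric polynomial of degree at most $2^T$. Apply \eqref{replace} to
$fV_L$, then Lemma~\ref{poly} with $\rho=fV_{L-1}\mu_T$, and then \eqref{replace} to $fV_{L-1}$. We get
\begin{equation}\label{step}
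\Big|\int f\,d\nu_L-\int f\,d\nu_{L-1}\Big|\leq2^{-L}\int f\,d\nu_{L-1}+O\big(2^{-2c_1g(T)}\|f\|_A\big),
\end{equation}
with a constant independent of $L_0$. Take $f=1$ and recall that $g(2^L)\geq L^{20}$. If $L_0$ is large
enough, every $\nu_L$ has total mass between $1/2$ and $2$. Let $\nu$ be a weak limit point of the
$\nu_L$. It is a non-zero measure, and its support is contained in that of $\mu$. Iterating
\eqref{step} over the stages after $L$ gives
\begin{equation}\label{limit}
\int f\,d\nu\leq2\int f\,d\nu_L+O\big(2^{-c_1g(T)}\|f\|_A\big)
\end{equation}
for every non-negative trigonometric polynomial $f$ of degree at most $2^{2T}$.

Next apply \eqref{replace} to $\Phi_LV_L$, and the second inequality of Lemma~\ref{poly} with
$\rho=V_{L-1}\mu_T$. Since $\|\Phi_L\|_A\leq2^{5L^2}$, we find $\int\Phi_L\,d\nu_L=O(2^{-L})$. By
\eqref{limit}, $\int\Phi_L\,d\nu=O(2^{-L})$ as well. Therefore, $\nu$-almost every $x$ satisfies
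$\Phi_L(x)\leq1$ for all large $L$.

Fix such an $x$ and a base $b$. Sort the integers $k<N$ according to the interval $[2^T,2^{2T})$ that
contains $b^k$. Only values $T=2^L\leq N\log_2b$ occur, and they satisfy $T/g(T)=O(N/g(N))$. Since $B$
tends to infinity with $L$, Lemma~\ref{count} applies to all these stages except a bounded number of
initial ones. Each stage contributes $O(L^{11}\sqrt\Lambda)=O(L^{41/2}\sqrt{T/g(T)})$ to
$N D_N(x,b)$. There are $O(\log N)$ stages. So \eqref{general} holds for $\nu$-almost every $x$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

In the case of polynomial decay, the measure $\nu$ is spread out enough to give a bound on Hausdorff
dimension.

\begin{lemma}\label{null}
Let $\mu$ have decay $g(n)=n$, and let $\nu$ be the measure built from it in the proof of
Theorem~\ref{fourier}. If $0<s<1$ and $\widehat\mu(\xi)=O(|\xi|^{-s/2})$, then every set of Hausdorff
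dimension less than $s$ is $\nu$-null.
\end{lemma}

\begin{proof}
Let $n$ be large and $M=2^{n-1}$. Let $T=2^L$ be the least power of $2$ above
$\max\{1,2/c_1\}\,n$. Apply \eqref{limit} to the translates of $F_M$, whose $A$-norm is $M$. By
\eqref{norm}, $V_L\leq2^{o(n)}$. Hence, pointwise,
\[
\nu*F_M\leq2^{o(n)}\,\mu*F_M+1 .
\]
By Parseval's identity, $\int(\mu*F_M)^2=O(M^{1-s})$. On a dyadic interval $I$ of length $2^{-n}$, the
function $\nu*F_M$ is at least a constant times $M\nu(I)$. It follows that
\[
\sum_{|I|=2^{-n}}\nu(I)^2\leq2^{-ns+o(n)} .
\]
Let $X$ have Hausdorff dimension less than $s'$, where $s'<s$. For every $n_0$, we can cover $X$ by
dyadic intervals of length at most $2^{-n_0}$, of which at most $2^{ns'}$ have length $2^{-n}$, for
each $n$. By the Cauchy--Schwarz inequality, their total mass is at most
$\sum_{n\geq n_0}2^{-n(s-s')/2+o(n)}$. This tends to $0$ as $n_0$ tends to infinity.
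\end{proof}

\begin{proof}[Proof of Corollary~\ref{dimension}]
For $0<s'<s$, take a probability measure on $X$ with Fourier transform $O(|\xi|^{-s'/2})$, and reduce
it modulo $1$. The associated $\nu$ is carried by the points of $X$, modulo $1$, that satisfy
\eqref{small}. By Lemma~\ref{null}, these points form a set of dimension at least $s'$.
\end{proof}

For finite exponents we use the following theorem.

\begin{lemma}[\citealp{Kau81}]\label{kaufman}
For every real $a>2$ there is a compactly supported probability measure $\mu$ with
$\widehat\mu(\xi)=O(|\xi|^{-1/a}\log|\xi|)$ as $|\xi|\to\infty$, such that every irrational point of
its support has irrationality exponent at least $a$.
\end{lemma}

For the infinite exponent we need a quantitative form of the construction of \citet{Blu00}, which
adapts Kaufman's. Rates of decay on the Liouville numbers are studied by \citet{PR24}. We include the
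short proof of the case we use.

\begin{lemma}\label{liouville}
There is a probability measure with decay $g(n)=n/\log_2n$ whose support contains only rational
numbers and Liouville numbers.
\end{lemma}

\begin{proof}
Let $\vartheta(\xi)=2^{-g(\log_2(|\xi|+8))}$. This function tends to $0$ more slowly than any negative
power of $|\xi|$. Fix a smooth $\varphi\geq0$ on $\R$, supported in $[-1,1]$ and with integral $1$. For
an integer $l\geq1$ and a large $M$, let $\mathcal P$ be the set of primes in $(M,2M]$, and put
\[
E_{l,M}(x)=\frac1{\#\mathcal P}\sum_{p\in\mathcal P}\sum_{k\in\Z}M^l\varphi\big(M^l(px-k)\big),
\qquad
\widehat{E_{l,M}}(\xi)=\frac1{\#\mathcal P}\sum_{p\in\mathcal P,\ p\mid\xi}
\widehat\varphi\Big(\frac{\xi}{pM^l}\Big).
\]
The Fourier coefficient is $1$ at $\xi=0$ and vanishes for $0<|\xi|\leq M$. At most $\log|\xi|/\log M$
primes of $\mathcal P$ divide a non-zero $\xi$, and $\#\mathcal P\geq M/(2\log M)$. So, for $|\xi|>M$
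and $\delta=1/(2l+4)$,
\[
\widehat{E_{l,M}}(\xi)=O\Big(\frac{\log|\xi|}{M}\min\Big\{1,\frac{M^{l+1}}{|\xi|}\Big\}\Big)
=O\big(|\xi|^{-2\delta}\big),
\]
with constants independent of $M$. For a fixed smooth function $f$, the inequality
$1+|\xi|\leq(1+|\eta|)(1+|\xi-\eta|)$ then gives
\[
\widehat{fE_{l,M}}(\xi)-\widehat f(\xi)=\sum_{|\eta|>M}\widehat{E_{l,M}}(\eta)\,\widehat f(\xi-\eta)
=O\big(M^{-\delta}(1+|\xi|)^{-\delta}\big).
\]
Start from $f_0=1$ and put $f_l=f_{l-1}E_{l,M_l}$. Choose $M_l\geq l$ so large that
$|\widehat{f_l}(\xi)-\widehat{f_{l-1}}(\xi)|\leq4^{-l}\vartheta(\xi)$ for all $\xi$. The measures
$f_l\,dx$ converge weakly to a measure of mass at least $2/3$ which, once normalized, has decay~$g$.
If $x$ is in its support, then for every $l$ there are integers $k$ and $p$, with $M_l<p\leq2M_l$, such
that $|px-k|\leq M_l^{-l}$. So $x$ is rational or Liouville.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
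For $a=\infty$, apply Theorem~\ref{fourier} to the measure of Lemma~\ref{liouville}. The point
obtained satisfies \eqref{small}. It is normal, hence irrational, hence a Liouville number.

Now let $a$ be finite. Let $\mu$ be Lebesgue measure if $a=2$, and the measure of Lemma~\ref{kaufman},
reduced modulo $1$, if $a>2$. Then $\widehat\mu(\xi)=O(|\xi|^{-s/2})$ for every $s<2/a$. Build $\nu$
from $\mu$ with $g(n)=n$. Almost every point for $\nu$ satisfies \eqref{small}. By Lemma~\ref{null},
$\nu$ vanishes on all sets of Hausdorff dimension less than $2/a$. In particular, $\nu$-almost every
point is irrational, and so has exponent at least $a$.

We exclude larger exponents by their dimension, as is done in \citet{BBS16}. By the theorem of
Jarn\'{\i}k and Besicovitch, the numbers of exponent at least $a+1/n$ form a set of dimension less than
$2/a$, for every $n\geq1$. All these sets are $\nu$-null. So the set of numbers that have exponent
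exactly $a$ and satisfy \eqref{small} has full $\nu$-measure. Its Hausdorff dimension is therefore at
least $2/a$. The same theorem shows that it is at most $2/a$.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}

We impose congruences on sums of binary digits, which is a familiar way of producing distributions of
small bias.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $L_0$ be large. For $L\geq L_0$ put $T=2^L$ and $q=q_L=2\lceil\sqrt{T/g(T)}\,\rceil$. Let $\mu$ be
the law of $\sum_{k\geq1}d_k2^{-k}$, where the digits $d_k\in\{0,1\}$ are chosen in independent groups.
The first $2^{L_0}$ digits are uniform. For each $L\geq L_0$, the digits with $T<k\leq2T$ are uniform
subject to
\begin{equation}\label{congruence}
\sum_{T<k\leq2T}d_k\equiv\frac{T+q}{2}\pmod q .
\end{equation}

The support of $\mu$ consists of numbers that have such an expansion. The conclusion is clear for
dyadic rationals. For any other $x$ in the support, the sum in \eqref{congruence} counts the $k$ in
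$[T,2T)$ with $\{2^kx\}\geq1/2$, and it differs from $T/2$ by at least $q/2$. Hence
\[
T\,D_T(x,2)+2T\,D_{2T}(x,2)\geq\sqrt{T/g(T)} .
\]
This gives the required lower bound for $N=T$ or for $N=2T$.

It remains to verify the decay. Let $\sigma_L$ be the law of $\sum_{T<k\leq2T}d_k2^{-k}$, and let
$\lambda_L$ be the law of the same sum for unconstrained uniform digits. Detecting \eqref{congruence}
with additive characters, we find $\widehat{\sigma_L}(\xi)=\Theta(\xi)/\Theta(0)$, where
\[
\Theta(\xi)=\sum_{j=0}^{q-1}e\Big(-\frac{j(T+q)}{2q}\Big)\prod_{T<k\leq2T}\frac{1+e(u_{j,k})}{2},
\qquad u_{j,k}=\frac jq-\frac{\xi}{2^k}.
\]
The term $j=0$ is $\widehat{\lambda_L}(\xi)$. For $j\neq0$, the identity $2u_{j,k+1}-u_{j,k}=j/q$ shows
that one of $u_{j,k}$ and $u_{j,k+1}$ is at distance at least $1/(3q)$ from $\Z$. So the product is at
most $\exp(-cT/q^2)$ in absolute value, for an absolute $c>0$. Since $q^2\leq16T/g(T)$ and
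$g(T)\geq L^{20}$, there is $c'>0$ such that, uniformly in $\xi$,
\[
\widehat{\sigma_L}(\xi)=\widehat{\lambda_L}(\xi)+O\big(2^{-c'g(T)}\big).
\]
Given a large $|\xi|$, choose $T=2^L$ with $2^{2T}\leq|\xi|<2^{4T}$. Then
\[
\big|\widehat{\lambda_L}(\xi)\,\widehat{\lambda_{L+1}}(\xi)\,\widehat{\lambda_{L+2}}(\xi)\big|
=\prod_{T<k\leq8T}\big|\cos(\pi\xi2^{-k})\big|
=\frac{|\sin(\pi\xi2^{-T})|}{2^{7T}\,|\sin(\pi\xi2^{-8T})|}\leq2^{-T}.
\]
The other groups of digits contribute factors of modulus at most $1$ to $\widehat\mu(\xi)$. Thus
$|\widehat\mu(\xi)|\leq2^{-T}+O(2^{-c'g(T)})$. If $|\xi|\geq2^n$, then $n<4T$, and so
$T\geq g(T)\geq g(n)/4$. Therefore $\mu$ has decay $g$.
\end{proof}

\end{document}
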